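\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\gap}{\mathrm{gap}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Packet routing with leading constant one:\\ The gap between makespan and congestion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study store-and-forward packet routing along fixed paths. Each edge carries one packet per step, at most $C$ paths share an edge, and each path has at most $D$ edges. Leighton, Maggs and Rao proved that all packets can be delivered in $O(C+D)$ steps. The best published form of their bound is $6.73(C+D)$, while the known lower bounds exceed $C$ only by $O(D)$.

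We determine how close to $C$ the makespan can be brought. For every $\eps\in(0,1]$, every instance has a schedule of length $(1+\eps)C+O(D/\sqrt{\eps})$, and the factor $1/\sqrt\eps$ is optimal. In particular, the bound $C+O(D)$ is false. The worst-case makespan is $C+\Theta(C^{1/3}D^{2/3})$ for $D\le C\le D^{5/2}$. For larger $C$, its excess over $C$ is $D^{3/2}$, up to a factor logarithmic in $C/D^{5/2}$. No bound depends on the size of the network. The upper bounds use the recent solution of the Koml\'os problem, and extend to acyclic job shops. The lower bounds hold already on leveled networks with one source and one sink.
\end{abstract}

\section{Introduction}

We consider the offline packet routing problem of Leighton, Maggs and Rao \cite{LMR}. Packets must travel through a network, each along a prescribed path. Crossing an edge takes one step, an edge carries one packet at a time, and packets may wait at vertices. The objective is to minimize the \emph{makespan}, the time at which the last packet is delivered.

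Two parameters bound the makespan from below. The \emph{congestion} $C$ is the largest number of paths through one edge, and the \emph{dilation} $D$ is the largest length of a path. By \cite{LMR}, makespan $O(C+D)$ is always achievable. When a large volume of traffic is sent over short paths, $C$ is much larger than $D$, and the constant in front of $C$ is what matters. A guarantee of $aC+O(D)$ promises only a fraction $1/a$ of the capacity of the busiest edge. This raises two questions.
\begin{itemize}
\item[1.] Does every instance have a schedule of length $C+O(D)$? This is what happens when all packets share one path, and to our knowledge no known example rules it out.
\item[2.] If not, how large must $b$ be for the bound $(1+\eps)C+bD$ to hold for all instances?
\end{itemize}

We show that the answer to the first question is no, and that the answer to the second is $b=\Theta(\eps^{-1/2})$. We also find the worst-case excess of the makespan over $C$, up to a constant factor when $C\le D^{5/2}$, and up to a logarithmic factor otherwise.

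The upper bounds come from an algorithm that we call \emph{Balanced Halving (BH)}. Informally, BH starts from a fluid schedule, in which each crossing of an edge is spread over a long time window. It then halves all windows repeatedly, choosing the halves so that the load on every edge stays almost even. The remaining unevenness is absorbed by a safety margin at each hop, which is sublinear in $C$.

The lower bounds come from a network with two kinds of traffic. Large bundles of packets share long paths, and a thin stream of other packets crosses these paths. A bundle loses time whenever the crossing traffic is uneven. We force the crossing packets to move so quickly that they cannot be reordered enough to make it even.

\subsection{Related Works}

The closest works are those on the constants in the theorem of \cite{LMR}, which was made algorithmic in \cite{LMRicha}. Scheideler \cite{Sch} obtained the bound $39(C+D)$, Peis and Wiese \cite{PW} obtained $23.4(C+D)$, and Harris and Srinivasan \cite{HS} obtained $6.73(C+D)$. All of these proofs use the Lov\'asz Local Lemma. For a long time, no lower bound essentially better than $C+D-1$ was known. Answering a question of Wiese \cite{Wi}, Rothvo\ss{} \cite{Ro} constructed instances that need $(1+10^{-5})(C+D)$ steps. Their excess over $C$ is still linear in $D$. The excess in our instances is of order up to $D^{3/2}$.

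Rothvo\ss{} \cite{Ro} also gave a simpler proof of the $O(C+D)$ bound, and BH takes its waiting scheme from that proof. Each path is cut into blocks on several levels. A packet waits at the start of a block, waits a complementary time at its end, and these waits are fixed one level at a time. We use binary choices and different block lengths, and we make the choices by vector balancing.

Bounds with leading constant one have been studied in job shop scheduling, with additive terms that depend on more than $C$ and $D$. Sevast'janov's vector rearrangement method gives $C+O(mD^3)$ on $m$ edges; see his survey \cite{Sev}. Bertsimas and Gamarnik \cite{BG} round a fluid relaxation and obtain $C+O(\sqrt C)$, where the constant depends on the set of routes. Bertsimas and Sethuraman \cite{BS} obtain $C+(I+2)D$, where $I$ is the number of distinct routes. Dai and Weiss \cite{DW} use safety stocks to keep the bottleneck busy in job shops with random processing times. Our additive terms are independent of $m$ and $I$.

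Our balancing tool is the constant bound in the Koml\'os problem, proved by Guo, Fang and Lu \cite{GFL}. An elementary proof is given in \cite{KL}, and a polynomial-time algorithm in \cite{GFL2}. Applying such a bound to coefficients in a multiscale basis is a standard device in discrepancy theory (see, e.g., \cite{MNT}). We combine it with Ciesielski's description of H\"older functions by their Faber--Schauder coefficients \cite{Ci}. Another link between discrepancy and scheduling appears in \cite{BRS}.

Finally, our lower bound uses the classical critical path estimate for flow shops, which connects permutation schedules with partial sums of vectors \cite{Sev}. The difficulty in our setting is that packets may be reordered at every vertex.

\subsection{Organization}

Section~\ref{sec:model} defines the model and the BH algorithm, and states the main results, Theorems~\ref{thm:upper} and~\ref{thm:lower}. These are proved in Sections~\ref{sec:upper} and~\ref{sec:lower}, respectively, which can be read independently. Section~\ref{sec:discussion} lists what remains open. The appendices prove two lemmas on signs that do not involve routing.

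\subsection{Notation and Conventions}

We write $[n]=\{1,\dots,n\}$, and $\Z_K$ for the integers modulo $K$. Logarithms are to base $2$. The constants in $O(\cdot)$, $\Omega(\cdot)$ and $\Theta(\cdot)$ are absolute, and we make no attempt to optimize them.

For $x\in\R^n$, let $x^\circ$ be the vector obtained by subtracting from each coordinate of $x$ the mean of the coordinates. A vector $h\in\{\pm1\}^n$ is \emph{balanced} if its coordinates sum to zero. The \emph{variation} of a sequence $\mathbf{x}=(x_1,\dots,x_L)$ of vectors is
\[
V(\mathbf{x})=\sum_{l=1}^{L-1}\|x_{l+1}-x_l\|_1 .
\]
We use the \emph{ramp} function $\rho$ and the \emph{tent} function $\varphi$, defined by
\[
\rho(x)=\max\{0,\min\{x,1\}\},\qquad \varphi(x)=\tfrac12\max\{0,\,1-|x-1|\}.
\]
Checking the intervals $[0,1]$ and $[1,2]$ shows that
\begin{equation}\label{eq:tent}
\rho(x-\beta)-\rho(x/2)=(1-2\beta)\,\varphi(x),\qquad \beta\in\{0,1\},\ x\in\R .
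\end{equation}

\section{Model and Main Results}\label{sec:model}

\subsection{Routing along Fixed Paths}

An \emph{instance} consists of a directed multigraph and a finite set of packets. Each packet has a path that does not repeat an edge. We number the edges of each path starting from $0$. A \emph{hop} is a pair $o=(j,i)$, which stands for the crossing by packet $j$ of edge number $i$ of its path. Each hop $o$ has a \emph{duration} $p_o\in(0,1]$.

A \emph{schedule} gives each hop a nonnegative start time. The hops of one packet must be performed one after another, in order, and hops on the same edge must not overlap in time. The makespan is the last completion time, and $\OPT$ is the least possible makespan. The congestion is the largest total duration of the hops on one edge. The dilation is the largest number of hops of one packet.

\medskip\noindent{\bf Unit Instances.} Packet routing is the case in which all durations equal $1$. Rounding all start times down then preserves feasibility, so we take them to be integers. \emph{Step $t$} is the time interval $[t-1,t)$.

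\medskip\noindent{\bf Acyclic Job Shops.} With general durations, the model is the nonpreemptive job shop in which no job visits a machine twice. Edges are machines, packets are jobs, and the unit of time is the length of the longest operation. Our upper bounds hold in this generality.

\subsection{Worst-Case Gap}

For positive integers $C$ and $D$, let $\gap(C,D)$ be the maximum of $\OPT-C$ over all unit instances with congestion at most $C$ and dilation at most $D$. Placing $C$ packets on one path of length $D$ shows that
\begin{equation}\label{eq:trivial}
\gap(C,D)\ge D-1 .
\end{equation}
For $\eps\in(0,1]$, let $b(\eps)$ be the least number $b$ such that every unit instance satisfies $\OPT\le(1+\eps)C+bD$, where $C$ and $D$ are its congestion and dilation.

\subsection{Balanced Halving (BH)}\label{ssec:bh}

BH makes its choices by means of the following lemma. Throughout, $\kappa=288$.

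\begin{lem}\label{lem:tent}
Let $\mathcal B$ be a finite set, and let $w$ be a positive integer. For each $B\in\mathcal B$, let $E_B$ be a set of at most $w$ edges. For each $e\in E_B$, let $p_{B,e}\in[0,1]$ and $\alpha_{B,e}\in\R$. Then there are signs $\sigma_B\in\{\pm1\}$ such that, for every edge $e$, the function
\[
g_e(x)=\sum_{B:\,e\in E_B}\sigma_B\,p_{B,e}\,\varphi(x-\alpha_{B,e})
\]
satisfies $|g_e(x)-g_e(y)|\le\kappa\sqrt w\,\min\{1,|x-y|^{3/4}\}$ for all $x,y\in\R$.
\end{lem}
\begin{proof}
See Appendix~\ref{app:tent}.
\end{proof}

The first parameter of BH is a real \emph{horizon} $H>1$. Put $S=\lceil\log H\rceil$ and $T_s=2^{-s}H$ for $0\le s\le S$, so that $T_S\in(1/2,1]$. The other parameters are positive integers: a \emph{margin} $Q$, and \emph{block lengths} $w_1,\dots,w_S$. A \emph{level-$s$ block} is the set of hops $(j,i)$ of one packet $j$ that have a given value of $\lfloor i/w_s\rfloor$.

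\medskip\noindent{\bf BH.} After level $s$, each hop $o$ has a \emph{window} $[a_s(o),\,a_s(o)+T_s]$.
\begin{itemize}
\item[1.] (Initial windows.) Set $a_0(j,i)=Qi+\sum_{s=1}^S T_s\lfloor i/w_s\rfloor$.
\item[2.] (Halving.) For $s=1,\dots,S$, apply Lemma~\ref{lem:tent} to the level-$s$ blocks, with $w=w_s$. Here $E_B$ is the set of edges of the block $B$. If $o$ is the hop of $B$ on $e$, then $p_{B,e}=p_o$ and $\alpha_{B,e}=a_{s-1}(o)/T_s$. Put $\beta_B=(1-\sigma_B)/2\in\{0,1\}$, and set
\[
a_s(o)=a_{s-1}(o)+\beta_BT_s\qquad\text{for all } o\in B .
\]
\item[3.] (Dispatching.) Give each hop the \emph{release time} $r(o)=\lfloor a_S(o)\rfloor$. Each edge performs its hops in order of release time, breaking ties arbitrarily. A hop starts as soon as it is released and the preceding hop on that edge is complete.
\end{itemize}
The dispatching rule ignores the order of hops along a path. We will show that this order is respected when $Q$ is large enough.

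The exponent $1/2$ can be read off from a single level. Blocks of $w$ hops with windows of length $T$ cost $T/w$ waiting time per hop. They leave a load error of order $\sqrt w$ on each edge, which must be covered either by the margin or by the spare capacity $\eps T$ of a window. The three quantities agree when $w=\eps^{-1}$ and $T=\eps^{-3/2}$, and their common value is $\eps^{-1/2}$. We will choose block lengths for which the costs of the other levels decay geometrically.

\subsection{Main Results}

\begin{thm}\label{thm:upper}
Consider an instance with durations in $(0,1]$, congestion at most $C$ and dilation at most $D$, where $C\ge1$ and $D$ is an integer. With suitable parameters, BH produces a schedule whose makespan is at most
\begin{itemize}
\item[(a)] $(1+\eps)C+O(D/\sqrt\eps)$, for any given $\eps\in(0,1]$;
\item[(b)] $C+O\big(D^{3/2}\,(1+\log(C/D^{5/2}))\big)$, if $C\ge D^{5/2}$.
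\end{itemize}
\end{thm}

\begin{thm}\label{thm:lower}
For all integers $C\ge1$ and $D\ge2$,
\[
\gap(C,D)\ \ge\ 2^{-42}\min\{C^{1/3}D^{2/3},\,D^{3/2}\}.
\]
\end{thm}

Together, the two theorems answer the questions of the introduction.

\begin{cor}\label{cor:main}
We have $b(\eps)=\Theta(\eps^{-1/2})$ for $\eps\in(0,1]$. Moreover, for $D\ge 2$,
\[
\gap(C,D)=\begin{cases}\Theta(D), & \text{if } C\le D,\\[2pt] \Theta(C^{1/3}D^{2/3}), & \text{if } D\le C\le D^{5/2}.\end{cases}
\]
For $C\ge D^{5/2}$, the gap is $\Omega(D^{3/2})$ and $O\big(D^{3/2}(1+\log(C/D^{5/2}))\big)$.
\end{cor}
\begin{proof}
The upper bounds on the gap follow from Theorem~\ref{thm:upper}, with $\eps=\min\{1,(D/C)^{2/3}\}$ in part (a). The lower bounds are \eqref{eq:trivial} and Theorem~\ref{thm:lower}. Part (a) also gives $b(\eps)=O(\eps^{-1/2})$.

It remains to bound $b(\eps)$ from below. Let $c=2^{-42}$. A single packet on a long path shows that $b(\eps)\ge1$, which suffices when $\eps>c/2$. Otherwise, let $x=\lfloor\sqrt{c/(2\eps)}\rfloor\ge1$. Take any integer $D\ge 2x^2$, and $C=x^3D$. By Theorem~\ref{thm:lower}, $cxD\le\eps x^3D+b(\eps)D$. Hence $b(\eps)\ge cx/2=\Omega(\eps^{-1/2})$.
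\end{proof}

\section{Upper Bound: Analysis of BH}\label{sec:upper}

We prove Theorem~\ref{thm:upper} in this section. Proposition~\ref{prop:upper} reduces it to one numerical condition on the parameters, which we verify in Section~\ref{ssec:params}.

\subsection{Key Proposition}

Define
\[
\Psi(z)=\frac{C}{H}\,z+\kappa\sum_{s=1}^S\sqrt{w_s}\,\min\{1,(z/T_s)^{3/4}\},\qquad z\ge0 .
\]

\begin{prop}\label{prop:upper}
Suppose that
\begin{equation}\label{eq:cond}
\Psi(z)\le z+Q-2\qquad\text{for all } z\ge0 .
\end{equation}
Then BH produces a feasible schedule, with makespan at most
\begin{equation}\label{eq:makespan}
H+QD+\sum_{s=1}^S T_s\lfloor (D-1)/w_s\rfloor .
\end{equation}
\end{prop}

The proof uses one lemma about paths and one about edges.

\begin{lem}\label{lem:path}
Consecutive hops of a packet satisfy $r(j,i+1)\ge r(j,i)+Q$. For every hop $o$, the number $r(o)+Q$ is at most \eqref{eq:makespan}.
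\end{lem}
\begin{proof}
Let $\beta_s(j,i)$ be the bit of the level-$s$ block that contains $(j,i)$. Then
\[
a_S(j,i)=Qi+\sum_{s=1}^ST_s\big(\lfloor i/w_s\rfloor+\beta_s(j,i)\big).
\]
Each bracket is constant within a level-$s$ block. From one block to the next, the floor increases by $1$ and the bit decreases by at most $1$. So each bracket is nondecreasing in $i$. Since $Q$ is an integer, the first claim follows. The second follows from $i\le D-1$ and $\sum_{s\ge1} T_s\le H$.
\end{proof}

\begin{lem}\label{lem:edge}
For every edge $e$ and all integers $u\le v$, the hops on $e$ with release times in $[u,v]$ have total duration at most $\Psi(v-u+2)$.
\end{lem}
\begin{proof}
Spread the duration of each hop uniformly over its window. After level $s$, the load on $e$ up to time $t$ is
\[
F_s(t)=\sum_{o\text{ on }e}p_o\,\rho\Big(\frac{t-a_s(o)}{T_s}\Big).
\]
The function $F_0$ is Lipschitz with constant $C/H$. Apply \eqref{eq:tent} to each hop, with $x=(t-a_{s-1}(o))/T_s$. Since $T_{s-1}=2T_s$ and $1-2\beta_B=\sigma_B$, we get
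\[
F_s(t)-F_{s-1}(t)=g_e(t/T_s),
\]
where $g_e$ is the function given by Lemma~\ref{lem:tent} at level $s$. Summing over $s$ yields $F_S(t+z)-F_S(t)\le\Psi(z)$ for all $t$ and all $z\ge0$.

If $r(o)\in[u,v]$, then the final window of $o$ lies in $[u,v+2]$, because $T_S\le1$. Such a hop contributes all of $p_o$ to $F_S(v+2)-F_S(u)$, and the other hops contribute nonnegative amounts.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
Consider a hop $o$ with release time $v$. Among $o$ and the hops performed before it on the same edge, take the last one that starts exactly at its release time, and call that time $u$. Such a hop exists, since the first hop on the edge is one.

From time $u$ until $o$ is complete, the edge works without interruption on hops with release times in $[u,v]$. By Lemma~\ref{lem:edge} and \eqref{eq:cond}, their total duration is at most $v-u+Q$. So $o$ is complete by time $v+Q$. By Lemma~\ref{lem:path}, the next hop of the same packet is not released before this time, and this time is at most \eqref{eq:makespan}.
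\end{proof}

\subsection{Proof of Theorem~\ref{thm:upper}}\label{ssec:params}

In both parts we choose a real number $K\ge1$ and put $\theta_s=T_s/K^3$. Call a level $s\in[S]$ \emph{low} if $\theta_s\le1$, and \emph{high} otherwise. The sums below are geometric. We use that $(1-2^{-\gamma})^{-1}$ is less than $2.5$, $4.9$, $6.3$ and $12.1$ for $\gamma=\frac34$, $\frac13$, $\frac14$ and $\frac18$, respectively. We also use $y^{3/4}\le1+y$ for $y\ge0$, and $(1+\eps)^{-1}\le1-\eps/2$ for $\eps\in(0,1]$.

On low levels we always take $w_s=\lceil T_s^{2/3}\rceil$. Since $T_s>1/2$, we have $K^2\theta_s^{2/3}\le w_s\le2K^2\theta_s^{2/3}$. Therefore
\begin{equation}\label{eq:low}
\sum_{s\text{ low}}\frac{T_s}{w_s}\le K\sum_{s\text{ low}}\theta_s^{1/3}\le5K,\qquad
\sum_{s\text{ low}}\sqrt{w_s}\le\sqrt2\,K\sum_{s\text{ low}}\theta_s^{1/3}\le7K .
\end{equation}

\medskip\noindent{\bf Part (a).} Let $K=6\sqrt{\kappa/\eps}$ and $H=(1+\eps)C$. On high levels take $w_s=\lceil K^2\theta_s^{5/4}\rceil\le 2K^2\theta_s^{5/4}$. Then
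\[
\sum_{s\text{ high}}\frac{T_s}{w_s}\le K\sum_{s\text{ high}}\theta_s^{-1/4}\le7K,
\]
and
\[
\sum_{s\text{ high}}\sqrt{w_s}\Big(\frac z{T_s}\Big)^{3/4}\le\sqrt2\,K\Big(\frac z{K^3}\Big)^{3/4}\sum_{s\text{ high}}\theta_s^{-1/8}\le18K+\frac{18z}{K^2}.
\]
Since $18\kappa/K^2=\eps/2$, this and \eqref{eq:low} give
\[
\Psi(z)\le(1-\eps/2)z+25\kappa K+\eps z/2=z+25\kappa K .
\]
So \eqref{eq:cond} holds with $Q=\lceil25\kappa K\rceil+2$. By Proposition~\ref{prop:upper}, the makespan is at most
\[
(1+\eps)C+(Q+12K)D=(1+\eps)C+O(D/\sqrt\eps).
\]

\medskip\noindent{\bf Part (b).} Let $K=\sqrt D$, $\eps=D^{3/2}/C\le1$ and $H=(1+\eps)C$. On high levels take $w_s=D$. These levels then contribute nothing to the sum in \eqref{eq:makespan}.

Put $R=6\kappa C/D\ge K^3$ and $\ell=1+\log(R/K^3)$. At most $\ell$ high levels have $T_s\le R$, and each of them adds at most $\kappa K$ to $\Psi(z)$. The levels with $T_s>R$ add at most
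\[
3\kappa K(z/R)^{3/4}\le3\kappa K+3\kappa Kz/R=3\kappa K+\eps z/2 .
\]
Together with \eqref{eq:low}, this gives $\Psi(z)\le z+\kappa K(10+\ell)$. So \eqref{eq:cond} holds with $Q=\lceil\kappa K(10+\ell)\rceil+2$, and the makespan is at most $C+D^{3/2}+(Q+5K)D$. Since $\ell=O(1+\log(C/D^{5/2}))$, the proof is complete. \qed

\medskip\noindent{\bf Remark.} BH needs one Koml\'os signing per level, for a matrix of polynomial size (see Appendix~\ref{app:tent}). These signings can be found by the polynomial-time real-RAM algorithm of \cite{GFL2}, at the cost of a larger constant $\kappa$.

\section{Lower Bound: Bundles and Cross Traffic}\label{sec:lower}

We prove Theorem~\ref{thm:lower} in this section. Section~\ref{ssec:instance} describes a family of unit instances, and Proposition~\ref{prop:lower} bounds their makespan. The construction needs sign vectors to which no slowly varying, nonconstant load can be nearly orthogonal.

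\begin{lem}\label{lem:signs}
Let $n\ge2$ be a power of two, and let $L$ be a positive multiple of $2^{20}n$. There are balanced vectors $h_1,\dots,h_L\in\{\pm1\}^n$ such that every sequence $\mathbf{x}=(x_1,\dots,x_L)$ in $\R^n$ satisfies
\[
\sum_{l=1}^L|\ip{h_l}{x_l}|\ \ge\ \frac18\sum_{l=1}^L\|x_l^\circ\|_2-2^{15}\sqrt n\;V(\mathbf{x}).
\]
\end{lem}
\begin{proof}
See Appendix~\ref{app:signs}.
\end{proof}

\subsection{The Instance}\label{ssec:instance}

Let $K\ge2$ be a power of two, and put $n=K^2$. Let $L$ be a positive multiple of $2^{20}n$, and let $r\ge L$ be an integer. Put $C=rK^3$ and $k=rn/2$. Fix $h_1,\dots,h_L$ as in Lemma~\ref{lem:signs}.

\medskip\noindent{\bf Network.} The vertices are $v_0,\dots,v_{3L+1}$. \emph{Layer $a$} is a set of parallel edges from $v_{a-1}$ to $v_a$. Every packet travels from $v_0$ to $v_{3L+1}$.
\begin{itemize}
\item For $l=0,\dots,L$, layer $3l+1$ is a \emph{gate layer}. It has one edge called the \emph{gate}, and $2K$ \emph{bypass} edges.
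\item For $l\in[L]$, layers $3l-1$ and $3l$ are \emph{test layers}. Each has $2K$ edges, labeled by the pairs $(g,\sigma)\in\Z_K\times\{\pm1\}$.
\end{itemize}

\noindent{\bf Cross Packets.} For each \emph{group} $g\in\Z_K$ and each $\nu\in[n]$, there are $r$ cross packets of \emph{type} $(g,\nu)$. They use every gate. In layers $3l-1$ and $3l$, they use the edge labeled $(g,h_l(\nu))$. There are $C$ cross packets in total. Since $h_l$ is balanced, exactly $k$ of them use each test edge.

\medskip\noindent{\bf Bundles.} For each $(b,\sigma)\in\Z_K\times\{\pm1\}$, there is a \emph{bundle} of $C-k$ packets with a common path. The bundle has its own bypass edge in each gate layer. It uses the edge $(b+l,\sigma)$ in layer $3l-1$, and the edge $(b+l,-\sigma)$ in layer $3l$. Each test edge is used by exactly one bundle.

\medskip
Thus every gate and every test edge carries exactly $C$ packets. The congestion is $C$, and the dilation is $3L+1$.

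\subsection{Key Proposition}

\begin{prop}\label{prop:lower}
The instance of Section~\ref{ssec:instance} has $\OPT\ge C+2^{-24}KL$.
\end{prop}

Fix a schedule, and write its makespan as $M=C+G$, where $G\ge0$. We will measure how uneven the cross traffic is, and bound this measure from above and from below.

Number the test layers $m=1,\dots,2L$ in order, so that layers $3l-1$ and $3l$ have numbers $2l-1$ and $2l$. For a bundle $B$ and an integer $t\in[0,M]$, let $c_m^B(t)$ be the number of cross packets that traverse the $m$th test edge of $B$ during steps $1,\dots,t$. For $m\in[2L-1]$, put
\[
f_m^B(t)=c_m^B(t)-c_{m+1}^B(t).
\]
Then $f_m^B(0)=f_m^B(M)=0$. The sum of $c_m^B(t)$ over all bundles counts the cross packets that have passed the $m$th test layer, so it is nonincreasing in $m$. Hence
\begin{equation}\label{eq:nonneg}
\sum_Bf_m^B(t)\ge0\qquad\text{for all $m$ and $t$.}
\end{equation}

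Let $W=K^3/4$ and $J=C/W=4r$. For $j\in[J]$, \emph{period $j$} consists of the steps $(j-1)W+1,\dots,jW$. Define
\[
\Delta_{m,j}^B=f_m^B(jW)-f_m^B((j-1)W),\qquad Z_j=\sum_B\sum_{m=1}^{2L-1}|\Delta_{m,j}^B| .
\]
The first of three lemmas shows that the bundles cannot tolerate large values of $Z_j$.

\begin{lem}\label{lem:bundle}
$\sum_{j=1}^JZ_j\le6KJG$.
\end{lem}
\begin{proof}
We first show that, for any bundle $B$ and any integers $0\le t_1\le\dots\le t_{2L-1}\le M$,
\begin{equation}\label{eq:critical}
\sum_{m=1}^{2L-1}f_m^B(t_m)\le G .
\end{equation}
Let $N_m(t)$ be the number of packets of either kind that traverse the $m$th test edge of $B$ during steps $1,\dots,t$. The packets of $B$ visit these edges in order, so $N_m(t)-N_{m+1}(t)\ge f_m^B(t)$. Put $t_0=0$ and $t_{2L}=M$. An edge carries one packet per step, and $N_{2L}(M)=C$. Therefore
\[
M\ \ge\ \sum_{m=1}^{2L}\big(N_m(t_m)-N_m(t_{m-1})\big)\ =\ C+\sum_{m=1}^{2L-1}\big(N_m(t_m)-N_{m+1}(t_m)\big),
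\]
which gives \eqref{eq:critical}.

Now fix an integer $d$. For each $B$, choose $t_m$ as follows, writing $j=m+d$. If $j<1$, take $t_m=0$. If $j>J$, take $t_m=M$. Otherwise, take whichever of $(j-1)W$ and $jW$ gives the larger value of $f_m^B$. This sequence is nondecreasing in $m$. In the first two cases $f_m^B(t_m)=0$, and in the third
\[
f_m^B(t_m)=\tfrac12\big(f_m^B((j-1)W)+f_m^B(jW)\big)+\tfrac12|\Delta_{m,j}^B| .
\]
Sum \eqref{eq:critical} over the $2K$ bundles and use \eqref{eq:nonneg}. The result is
\[
\sum_B\ \sum_{m:\ m+d\in[J]}|\Delta_{m,m+d}^B|\le4KG .
\]
The pairs $(m,j)$ give at most $J+2L\le3J/2$ values of $d=j-m$. Summing over these values proves the lemma.
\end{proof}

The second lemma shows that the gates keep the cross traffic steady and fast. Let $X_{a,j}$ be the vector, indexed by types, that counts the cross packets traversing layer $a$ during period $j$.

\begin{lem}\label{lem:gates}
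\begin{itemize}
\item[(i)] For every $j$, we have $\sum_{a=1}^{3L}\|X_{a+1,j}-X_{a,j}\|_1\le2G$.
\item[(ii)] Let $a$ be a gate layer. Then $\|X_{a,j}\|_1\le W$ for all $j$. If $G\le C/4$, then $\|X_{a,j}\|_1\ge W/2$ for at least $J/2$ values of $j$.
\end{itemize}
\end{lem}
\begin{proof}
Let $0\le t\le M$. By time $t$, at most $t$ cross packets have passed any given gate. Also, at least $C-(M-t)=t-G$ have passed it, since the rest must pass by time $M$. Applying this to the first and last gates shows that at most $G$ cross packets are at the vertices $v_1,\dots,v_{3L}$ at time $t$.

The vector $X_{a,j}-X_{a+1,j}$ is the change, over period $j$, in the numbers of cross packets of each type at $v_a$. Its $1$-norm is at most the number of cross packets at $v_a$ at the start of the period plus the number at its end. Summing over $a$ gives (i).

The first claim of (ii) is the capacity of the gate. Taking $t=C$ above gives $\sum_j(W-\|X_{a,j}\|_1)\le G$. So at most $2G/W\le J/2$ periods have $\|X_{a,j}\|_1<W/2$.
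\end{proof}

The third lemma shows that such traffic must be uneven. Call a pair $(l,j)\in[L-1]\times[J]$ \emph{busy} if $\|X_{3l+1,j}\|_1\ge W/2$. Let $L_j$ be the number of busy pairs with second coordinate $j$.

\begin{lem}\label{lem:uneven}
For every $j$, we have $Z_j\ge K^2L_j/24-(2^{17}K+6)G$.
\end{lem}
\begin{proof}
Fix $j$ and drop it from the notation. Put $\delta_a=\|X_{a+1}-X_a\|_1$, so that $\sum_a\delta_a\le2G$ by Lemma~\ref{lem:gates}(i). For $l\in[L]$ and $g\in\Z_K$, let $x_l^g\in\Z^n$ be the part of $X_{3l+1}$ that belongs to group $g$, and let $y_l^g=\|x_l^g\|_1$.

First consider $m=2l-1$. For the bundle $B$ that uses $(g,\sigma)$ in layer $3l-1$, we have
\[
\Delta_m^B=\sum_{\nu:\,h_l(\nu)=\sigma}X_{3l-1}(g,\nu)-\sum_{\nu:\,h_l(\nu)=-\sigma}X_{3l}(g,\nu).
\]
If both vectors are replaced by $X_{3l+1}$, the right side becomes $\sigma\ip{h_l}{x_l^g}$. The edges of a test layer partition the types, so the total error over all bundles is at most $(\delta_{3l-1}+\delta_{3l})+\delta_{3l}$. Hence
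\begin{equation}\label{eq:odd}
\sum_B|\Delta_{2l-1}^B|\ge2\sum_g|\ip{h_l}{x_l^g}|-\delta_{3l-1}-2\delta_{3l}.
\end{equation}

Next consider $m=2l$, with $l<L$. The two bundles that use the edges $(g,\pm1)$ in layer $3l$ use the edges $(g+1,\pm1)$ in layer $3l+2$. Their values of $\Delta_m^B$ add up to
\[
\sum_\nu X_{3l}(g,\nu)-\sum_\nu X_{3l+2}(g+1,\nu).
\]
Replacing both vectors by $X_{3l+1}$ again, we obtain
\begin{equation}\label{eq:even}
\sum_B|\Delta_{2l}^B|\ge\sum_g|y_l^g-y_l^{g+1}|-\delta_{3l}-\delta_{3l+1}.
\end{equation}

Sum \eqref{eq:odd} and \eqref{eq:even} over $l$. The error terms total at most $3\sum_a\delta_a\le6G$. For each $g$, apply Lemma~\ref{lem:signs} to the sequence $(x_1^g,\dots,x_L^g)$. The variations of these $K$ sequences add up to at most $2G$, and $\sqrt n=K$. Therefore
\[
Z_j\ge\sum_{l=1}^{L-1}\Phi_l-(2^{17}K+6)G,\qquad\text{where}\quad
\Phi_l=\frac14\sum_g\|(x_l^g)^\circ\|_2+\sum_g|y_l^g-y_l^{g+1}|\ \ge 0 .
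\]

It remains to show that $\Phi_l\ge n/24$ when $(l,j)$ is busy. By Lemma~\ref{lem:gates}(ii), the mean of $y_l^g$ over $g$ then lies in $[n/8,n/4]$. If two of the numbers $y_l^g$ differ by at least $n/16$, the second sum in $\Phi_l$ is at least $n/16$. Otherwise, all of them lie in $[n/16,n/2]$. A nonnegative integer vector $x\in\Z^n$ whose sum $y$ lies in this range satisfies
\[
\|x^\circ\|_2^2=\|x\|_2^2-y^2/n\ \ge\ y-y^2/n\ \ge\ y/2\ \ge\ n/32 .
\]
So the first term of $\Phi_l$ is at least $\frac14\cdot K\cdot\frac K6=\frac n{24}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
If $G>C/4$, we are done, because $C\ge KL$. Otherwise, Lemma~\ref{lem:gates}(ii) gives $\sum_jL_j\ge(L-1)J/2\ge LJ/4$. Lemmas~\ref{lem:bundle} and~\ref{lem:uneven} now yield
\[
6KJG\ \ge\ \frac{K^2LJ}{96}-J(2^{17}K+6)G .
\]
Since $K\ge 2$, this implies $G\ge KL/\big(96(2^{17}+9)\big)\ge2^{-24}KL$.
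\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}

Let $\mu=\min\{(C/D)^{1/3},D^{1/2}\}$. We must show that $\gap(C,D)\ge2^{-42}\mu D$. If $\mu<2^{15}$, this follows from \eqref{eq:trivial}.

Otherwise, let $K$ be the largest power of two with $K\le2^{-14}\mu$. Then $K\ge2$, $K\ge2^{-15}\mu$ and $K^2\le2^{-28}D$. Let $L$ be the largest multiple of $2^{20}K^2$ with $3L+1\le D$. Then $L\ge D/3-2^{-8}D\ge D/4$. Let $r=\lfloor C/K^3\rfloor$. Since $K^3\le C/D$, we have $r\ge D\ge L$.

The instance with these parameters has congestion at most $C$ and dilation at most $D$. By Proposition~\ref{prop:lower},
\[
\OPT\ \ge\ (C-K^3)+2^{-26}KD\ \ge\ C+2^{-27}KD\ \ge\ C+2^{-42}\mu D ,
\]
where the second inequality uses $K^3\le2^{-28}KD$. \qed

\medskip\noindent{\bf Remark.} Parallel edges are not essential. Subdividing every edge gives a simple leveled network in which all routes are shortest paths. This doubles the dilation, preserves the congestion, and cannot decrease $\OPT$.

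\section{Discussion}\label{sec:discussion}

We have shown that using a fraction $1-\eps$ of the capacity of the busiest edge costs $\Theta(\eps^{-1/2})$ time per hop in the worst case. The two proofs meet at the same scale $K\approx\eps^{-1/2}$. In BH, the critical level has blocks of $K^2$ hops and windows of length $K^3$. In the lower bound, the sign vectors have dimension $K^2$, and the periods have length of order $K^3$.

Our results leave three things open. First, for $C>D^{5/2}$ the bounds differ by the factor $1+\log(C/D^{5/2})$. We do not know whether $\gap(C,D)$ stays bounded as $C\to\infty$ with $D$ fixed. Second, our constants are large, and we do not improve the bound $6.73(C+D)$ when $C$ and $D$ are comparable. Third, BH is offline and does not attempt to keep queues short. It would be interesting to know what buffer sizes are needed for the same makespan.

\appendix

\section{Proof of Lemma~\ref{lem:tent}}\label{app:tent}

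We use the following theorem.

\begin{thm}[Guo, Fang and Lu \cite{GFL}]\label{thm:komlos}
For any finitely many vectors $u_1,\dots,u_N\in\R^d$ with $\|u_i\|_2\le1$, there are signs $\sigma_i\in\{\pm1\}$ with $\|\sum_i\sigma_iu_i\|_\infty\le3\sqrt{2\pi}<8$.
\end{thm}

For a function $f:\R\to\R$, let $\lambda_{0,k}(f)=f(k)$ for $k\in\Z$. For $m\ge1$ and odd $k$, let
\[
\lambda_{m,k}(f)=f(k2^{-m})-\tfrac12\Big(f\big((k-1)2^{-m}\big)+f\big((k+1)2^{-m}\big)\Big).
\]

First let $f$ be a translate of $\varphi$. At most two of the numbers $\lambda_{0,k}(f)$ are nonzero, and each is at most $1/2$. For $m\ge1$, the number $\lambda_{m,k}(f)$ vanishes unless one of the three corners of $f$ lies in the open interval $((k-1)2^{-m},(k+1)2^{-m})$. These intervals are disjoint, so at most three values of $k$ contribute. Each has $|\lambda_{m,k}(f)|\le2^{-m}/2$, because $f$ is $\frac12$-Lipschitz. Hence
\begin{equation}\label{eq:norm}
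\sum_{m,k}\big(2^{3m/4}\lambda_{m,k}(f)\big)^2\le\frac12+\frac34\sum_{m\ge1}2^{-m/2}<4 .
\end{equation}

Let $m_0=\lceil4\log|\mathcal B|\rceil$. For $B\in\mathcal B$, define a vector $u_B$ with coordinates $(e,m,k)$, where $m\le m_0$, by
\[
u_B(e,m,k)=2^{3m/4}\,p_{B,e}\,\lambda_{m,k}\big(\varphi(\cdot-\alpha_{B,e})\big)\quad\text{if } e\in E_B,
\]
and $u_B(e,m,k)=0$ otherwise. It has at most $(2+3m_0)|E_B|$ nonzero coordinates, and $\|u_B\|_2\le2\sqrt w$ by \eqref{eq:norm}. Put $A=16\sqrt w$. Theorem~\ref{thm:komlos} gives signs such that
\begin{equation}\label{eq:coef}
|\lambda_{m,k}(g_e)|\le A\,2^{-3m/4}
\end{equation}
for all $e$, $k$ and $m\le m_0$. For $m>m_0$, inequality \eqref{eq:coef} holds for any signs, because $|\lambda_{m,k}(g_e)|\le|\mathcal B|\,2^{-m}\le2^{-3m/4}$.

Fix $e$. Let $P_m$ be the piecewise linear interpolant of $g_e$ on the grid $2^{-m}\Z$. Put $d_0=P_0$, and $d_m=P_m-P_{m-1}$ for $m\ge1$. Since $g_e$ is continuous, $g_e=\sum_{m\ge0}d_m$ pointwise. The function $d_m$ is linear between consecutive points of $2^{-m}\Z$. Its value at each such point is either $0$ or one of the numbers $\lambda_{m,k}(g_e)$. With $\delta=|x-y|$, it follows from \eqref{eq:coef} that
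\[
|g_e(x)-g_e(y)|\le2A\sum_{m\ge0}2^{-3m/4}\min\{1,2^m\delta\}.
\]
The last sum is always less than $2.5$. If $\delta\le1$, the terms with $2^m\delta\le1$ add up to at most $6.3\,\delta^{3/4}$, and the others to at most $2.5\,\delta^{3/4}$. So the sum is at most $9\min\{1,\delta^{3/4}\}$. Since $18A=\kappa\sqrt w$, the lemma follows. \qed

\section{Proof of Lemma~\ref{lem:signs}}\label{app:signs}

It suffices to treat $L=2^{20}n$. For a multiple of this length, repeat the vectors periodically and add the inequalities. Note that $L$ is now a power of two. Let $h_1,\dots,h_L$ be independent, uniformly random balanced vectors. Call $x\in\R^n$ \emph{centered} if $x=x^\circ$.

\medskip\noindent{\bf Step 1: a fixed vector.} We show that every centered $x$ satisfies
\begin{equation}\label{eq:first}
\E|\ip{h_l}{x}|\ge\tfrac14\|x\|_2 .
\end{equation}
Generate $h_l$ by choosing a uniformly random perfect matching of $[n]$, and then giving opposite signs to the two members of each pair, by independent fair coins. Given the matching, $Y=\ip{h_l}{x}$ is a sum of the differences $x(\nu)-x(\nu')$ over the pairs, with independent random signs. The squares of these differences add up to at most $2\|x\|_2^2$. So $\E Y^4\le3(2\|x\|_2^2)^2=12\|x\|_2^4$. Since $x$ is centered, $\E Y^2=\frac n{n-1}\|x\|_2^2$. H\"older's inequality gives $\E|Y|\ge(\E Y^2)^{3/2}/(\E Y^4)^{1/2}\ge\|x\|_2/\sqrt{12}$, which implies \eqref{eq:first}.

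\medskip\noindent{\bf Step 2: sums without absolute values.} For a sequence $\mathbf{x}=(x_1,\dots,x_L)$ of centered vectors, put
\[
\|\mathbf{x}\|_*=\sum_l\|x_l\|_2+128\sqrt L\;V(\mathbf{x}),
\]
and let $\mathcal U$ be the set of such sequences with $\|\mathbf{x}\|_*\le1$. We show that
\begin{equation}\label{eq:linear}
\E\sup_{\mathbf{x}\in\mathcal U}\Big|\sum_l\ip{h_l}{x_l}\Big|\le\frac1{32}.
\end{equation}

Fix $\nu\in[n]$. The signs $h_1(\nu),\dots,h_L(\nu)$ are independent and fair. For a power of two $N\le L$, cut $[L]$ into $N$ intervals of equal length. Call $N$ \emph{good} if, on each of these intervals, all initial partial sums of the signs have absolute value at most $\sqrt L$. The value $N=L$ is good. Let $N_\nu$ be the least good value. By Hoeffding's maximal inequality and a union bound, $N$ fails to be good with probability at most $2Ne^{-N/2}$. If $N_\nu=2N$, then $N$ is not good. Hence
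\[
\E N_\nu^2\le1+\sum_{N=1,2,4,\dots}8N^3e^{-N/2}<196 .
\]

Let $I$ be one of the $N_\nu$ intervals, let $l^*$ be its last element, and let $V_I$ be the variation of the numbers $x_l(\nu)$ over $l\in I$. Summation by parts gives
\[
\Big|\sum_{l\in I}h_l(\nu)x_l(\nu)\Big|\le\sqrt L\,\big(|x_{l^*}(\nu)|+V_I\big)\le\sqrt L\,\Big(\frac{N_\nu}L\sum_{l\in I}|x_l(\nu)|+2V_I\Big).
\]
Sum over $I$ and $\nu$, and apply the Cauchy--Schwarz inequality in $\nu$. This yields
\[
\Big|\sum_l\ip{h_l}{x_l}\Big|\le\Big(\frac1L\sum_\nu N_\nu^2\Big)^{1/2}\sum_l\|x_l\|_2+2\sqrt L\;V(\mathbf{x}).
\]
On $\mathcal U$, the right side is at most $(\frac1L\sum_\nu N_\nu^2)^{1/2}+\frac1{64}$. The expectation of this is at most $14\sqrt{n/L}+\frac1{64}\le\frac1{32}$, which proves \eqref{eq:linear}.

\medskip\noindent{\bf Step 3: all sequences at once.} Let $\xi_1,\dots,\xi_L$ be independent fair signs, independent of the $h_l$. The contraction principle \cite[Theorem~4.12]{LT} states that, for a bounded set $\mathcal T\subset\R^L$ and a $1$-Lipschitz function $\psi$ with $\psi(0)=0$,
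\[
\E\sup_{t\in\mathcal T}\Big|\sum_l\xi_l\psi(t_l)\Big|\le2\,\E\sup_{t\in\mathcal T}\Big|\sum_l\xi_lt_l\Big| .
\]
Apply the symmetrization inequality, and then this principle with $\psi(t)=|t|$, conditionally on the $h_l$. We get
\begin{align*}
\E\sup_{\mathbf{x}\in\mathcal U}\sum_l\Big(\E|\ip{h_l}{x_l}|-|\ip{h_l}{x_l}|\Big)
&\le2\,\E\sup_{\mathbf{x}\in\mathcal U}\Big|\sum_l\xi_l\,|\ip{h_l}{x_l}|\Big|\\
&\le4\,\E\sup_{\mathbf{x}\in\mathcal U}\Big|\sum_l\ip{\xi_lh_l}{x_l}\Big|\ \le\ \frac18 .
\end{align*}
The last inequality is \eqref{eq:linear}, since $(\xi_lh_l)_l$ has the same law as $(h_l)_l$.

Fix a realization of $h_1,\dots,h_L$ for which the first supremum is at most $1/8$. By homogeneity and \eqref{eq:first}, every sequence of centered vectors satisfies
\[
\sum_l|\ip{h_l}{x_l}|\ \ge\ \frac14\sum_l\|x_l\|_2-\frac18\|\mathbf{x}\|_*\ =\ \frac18\sum_l\|x_l\|_2-16\sqrt L\;V(\mathbf{x}).
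\]
For a general sequence, apply this to $(x_l^\circ)_l$. Centering does not change $\ip{h_l}{x_l}$, because $h_l$ is balanced, and it at most doubles the variation. Since $32\sqrt L=2^{15}\sqrt n$, the lemma follows. \qed

\begin{thebibliography}{99}

\bibitem{BRS} N.~Bansal, L.~Rohwedder and O.~Svensson. Flow time scheduling and prefix Beck--Fiala. In \emph{Proc.\ STOC}, 2022.

\bibitem{BG} D.~Bertsimas and D.~Gamarnik. Asymptotically optimal algorithms for job shop scheduling and packet routing. \emph{J.\ Algorithms}, 33:296--318, 1999.

\bibitem{BS} D.~Bertsimas and J.~Sethuraman. From fluid relaxations to practical algorithms for job shop scheduling: the makespan objective. \emph{Math.\ Program.}, 92:61--102, 2002.

\bibitem{Ci} Z.~Ciesielski. On the isomorphisms of the spaces $H_\alpha$ and $m$. \emph{Bull.\ Acad.\ Polon.\ Sci.}, 8:217--222, 1960.

\bibitem{DW} J.~G.~Dai and G.~Weiss. A fluid heuristic for minimizing makespan in job shops. \emph{Oper.\ Res.}, 50:692--707, 2002.

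\bibitem{GFL} S.~Guo, E.~X.~Fang and J.~Lu. Vector balancing via directional total variation. arXiv:2609.11189, 2026.

\bibitem{GFL2} S.~Guo, E.~X.~Fang and J.~Lu. Vector balancing in polynomial time. arXiv:2609.23540, 2026.

\bibitem{HS} D.~G.~Harris and A.~Srinivasan. The Moser--Tardos framework with partial resampling. \emph{J.\ ACM}, 66, 2019. arXiv:1406.5943.

\bibitem{KL} S.~R.~Karingula and S.~Lovett. An elementary proof of the Koml\'os conjecture. arXiv:2609.20979, 2026.

\bibitem{LT} M.~Ledoux and M.~Talagrand. \emph{Probability in Banach Spaces}. Springer, 1991.

\bibitem{LMR} F.~T.~Leighton, B.~M.~Maggs and S.~B.~Rao. Packet routing and job-shop scheduling in $O(\text{congestion}+\text{dilation})$ steps. \emph{Combinatorica}, 14:167--186, 1994.

\bibitem{LMRicha} F.~T.~Leighton, B.~M.~Maggs and A.~W.~Richa. Fast algorithms for finding $O(\text{congestion}+\text{dilation})$ packet routing schedules. \emph{Combinatorica}, 19:375--401, 1999.

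\bibitem{MNT} J.~Matou\v{s}ek, A.~Nikolov and K.~Talwar. Factorization norms and hereditary discrepancy. \emph{Int.\ Math.\ Res.\ Not.}, 2020.

\bibitem{PW} B.~Peis and A.~Wiese. Universal packet routing with arbitrary bandwidths and transit times. In \emph{Proc.\ IPCO}, 2011.

\bibitem{Ro} T.~Rothvo\ss. A simpler proof for $O(\text{congestion}+\text{dilation})$ packet routing. In \emph{Proc.\ IPCO}, 2013. arXiv:1206.3718.

\bibitem{Sch} C.~Scheideler. \emph{Universal Routing Strategies for Interconnection Networks}. LNCS 1390, Springer, 1998.

\bibitem{Sev} S.~V.~Sevast'janov. On some geometric methods in scheduling theory: a survey. \emph{Discrete Appl.\ Math.}, 55:59--82, 1994.

\bibitem{Wi} A.~Wiese. \emph{Packet Routing and Scheduling}. Dissertation, TU Berlin, 2011.

\end{thebibliography}

\end{document}
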